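\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
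\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{div}

\title{Conilpotent blowups and Du Val points in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension, the Poisson singularities that admit no blowup with Poisson exceptional divisor. For a Poisson manifold, or more generally a Poisson variety with klt singularities, either the degeneracy locus contains the centre of such a blowup, or the variety is everywhere locally a finite quotient of a flat deformation of a symplectic singularity, parameterized by Casimir functions. This extends the Du Val points found in dimension three by Lapointe--Matviichuk--Pym--Zupancic. No integrability of the symplectic foliation is assumed: the Casimirs are produced by the proof. We also show that a Poisson subvariety with generically abelian conormal Lie algebra has rational singularities once its singular locus contains no such centre. The main tools are a bound on the poles of polyvector fields, obtained from Monge--Amp\`ere equations, and a finite generation theorem for quasi-affine Poisson varieties.
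\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}
Most blowups of a Poisson variety introduce poles in the bracket. Polishchuk \cite[\S8]{Pol} showed that the blowup of an ideal $\fa$ is Poisson, with Poisson exceptional divisor, provided that
\begin{equation}\label{eq:conilp}
\{\fa,\cO\}\subset\fa \qquad\text{and}\qquad \{\fa,\fa\}\subset\fa^2 .
\end{equation}
We call the subscheme defined by a nonzero proper ideal satisfying \eqref{eq:conilp} a \defn{conilpotent centre}. The name is borrowed from Lapointe--Matviichuk--Pym--Zupancic \cite{LMPZ}: a sufficiently divisible step in the filtration of one of their conilpotent weighted centres satisfies \eqref{eq:conilp}.

In \cite{LMPZ}, weighted blowups are used to simplify Poisson subvarieties of smooth threefolds. For surfaces, the process stops exactly at the \emph{Du Val points}, where the surface is a Du Val singularity $f=0$ and the bracket is a unit times the Jacobian bracket of $f$. The argument rests on normal forms for three-dimensional brackets, and the case of higher dimension is left open there.

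A theory of Poisson desingularization in higher dimension has to know where to stop. Which singularities cannot be blown up at all? Normal forms are no longer available, and a typical Poisson structure has transcendental leaves and no Casimir functions. We show that the answer is nevertheless the direct analogue of the three-dimensional one.

\subsection{Results}
We work over $\CC$, and varieties are irreducible. The \defn{degeneracy locus} $\Sigma$ of a normal Poisson variety $(X,\sigma)$ is the set of points where $X$ is singular or the rank of $\sigma$ is less than its generic value. By a \defn{symplectic singularity} we mean a normal Gorenstein Poisson germ with canonical singularities whose bracket is nondegenerate on the regular locus. We allow formal germs and regular germs. For algebraic germs this is Beauville's notion \cite{Bea}, by \cite[Theorem 6]{Nam}.

\begin{definition}\label{def:DV}
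A closed point $p\in X$ is a \defn{Du Val point} if there is a Poisson isomorphism $\widehat\cO_{X,p}\cong\hR^{\Gamma}$, where $\hR$ is a complete normal local Poisson domain and $\Gamma$ is a finite group of Poisson automorphisms, such that:
\begin{enumerate}
\item there is a regular sequence $f_1,\dots,f_q\in\hR$ of Casimirs for which $Y=\Spec \hR/(f_1,\dots,f_q)$ is a symplectic singularity;
\item $\Gamma$ preserves $Y$ and acts faithfully on it.
\end{enumerate}
\end{definition}

Thus $\Spec\hR$ is a flat Poisson deformation of $Y$ over a smooth base. Points outside $\Sigma$ are Du Val. So is the origin in the dual of a semisimple Lie algebra, with $Y$ the nilpotent cone. On a smooth threefold, the Du Val points in $\Sigma$ are those of \cite{LMPZ}.

A valuation $\nu$ of $\CC(X)$ is \defn{conilpotent} if $\nu(\{g,h\})\ge\nu(g)+\nu(h)$ for all $g,h$. Such valuations are studied in \cite{HTWZ} under the name of Poisson valuations.

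\begin{theorem}\label{thm:main}
Let $X$ be a quasi-projective Poisson variety with klt singularities. The following are equivalent:
\begin{enumerate}
\item No conilpotent centre is supported in $\Sigma$.
\item No conilpotent divisorial valuation is centred in $\Sigma$.
\item Every point of $X$ is a Du Val point.
\end{enumerate}
If $X$ is smooth and these conditions hold, then the groups $\Gamma$ may be taken trivial and the Casimirs $f_i$ holomorphic.
\end{theorem}

The theorem applies to every open subset of $X$. Hence a point that is not Du Val is a limit of points of $\Sigma$ at which $X$ can be blown up. It is easy to see that fibres of Casimirs can be blown up (see \cite{CH}). The substance of the theorem is that Casimirs must exist when nothing in $\Sigma$ can be blown up. In particular, symplectic singularities can be characterized without any assumption on the rank of the bracket:

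\begin{corollary}\label{cor:symp}
A klt Poisson variety has symplectic singularities if and only if none of its completed local rings contains a nonzero proper ideal satisfying \eqref{eq:conilp}.
\end{corollary}

There is a companion statement for subvarieties. The normal surfaces with rational singularities in a smooth threefold are those with Du Val singularities, so it again generalizes what is found in \cite{LMPZ}.

\begin{theorem}\label{thm:sub}
Let $X$ be a smooth quasi-projective Poisson variety, and let $Y\subsetneq X$ be a closed subvariety whose ideal satisfies \eqref{eq:conilp} at the generic point of $Y$. If no conilpotent centre is supported in $Y_{\mathrm{sing}}$, then $Y$ is normal with rational singularities.
\end{theorem}

The hypothesis holds for all Poisson hypersurfaces, and for all Poisson subvarieties not contained in $\Sigma$. The non-nilpotent points of \cite{LMPZ} show that it cannot be dropped.

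The proofs use three intermediate results.
\begin{itemize}
\item Theorem \ref{thm:key} and Proposition \ref{prop:poles} bound the poles of a polyvector field by log discrepancies, on a quasi-affine variety whose ring of functions need not be finitely generated.
\item Theorem \ref{thm:centre} converts conilpotent valuations into conilpotent centres.
\item Theorem \ref{thm:fg} says that a quasi-affine Poisson manifold with a volume form has a finitely generated ring of functions, unless a conilpotent valuation is centred on its boundary.
\end{itemize}
We apply the last of these to the bundle of frames transverse to the symplectic foliation. On its affine closure the conormal sheaf of the foliation is free, so the foliation can be integrated by Malgrange's method.

\subsection{Implications and related questions}

\subsubsection{Termination}
Theorems \ref{thm:main} and \ref{thm:sub} identify the singularities at which blowing up must stop, and they produce a centre in all other cases. We do not prove that repeated blowups terminate, and our blowups need not be orbifolds. When $X$ is singular, we obtain only formal Casimirs.

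\subsubsection{Extension of forms}
For finitely generated rings, Proposition \ref{prop:poles} is a form of the extension theorems of Greb--Kebekus--Kov\'acs--Peternell \cite{GKKP} and Kebekus--Schnell \cite{KS}. We need it before finite generation is known, which requires a different proof. That proof combines special Fujita approximations \cite{Tru}, the regularized Bochner technique of \cite{CGP,Gue}, and comparison with an auxiliary Monge--Amp\`ere equation as in \cite{GPT}.

\subsubsection{Singular Frobenius theorems}
Malgrange \cite{Mal} constructs first integrals for foliations with free conormal sheaf and singular set of codimension at least three. Versions in codimension one on singular spaces appear in \cite{CL,CS}. Section \ref{sec:casimirs} follows the same scheme. The new point is that conilpotent centres are the only obstruction to arranging its hypotheses, in any codimension.

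\section{Valuations and conilpotent centres}

\subsection{Valuations}\label{sec:val}
Valuations are real and trivial on $\CC$. A \defn{divisorial} valuation is a positive rational multiple of $\ord_E$, for a prime divisor $E$ on some normal model. Its restriction to a subfield is divisorial or trivial \cite[Lemma 4.1]{BHJ}. We write $\nu\le\mu$ on a variety if $\nu(\fa)\le\mu(\fa)$ for all ideal sheaves $\fa$.

Let $W$ be a smooth projective variety with log discrepancy function $A_W$. For a nonzero rational $m$-canonical form $s$, put $K_s=\frac1m\Div(s)$ and
\[
A_s(\nu)=A_W(\nu)+\nu(K_s).
\]
This does not depend on the model $W$. For a big $\QQ$-divisor $L$, let $\nu\|L\|$ be the infimum of $\nu(D)$ over effective $D\sim_\QQ L$. We use two facts from \cite[\S\S4--6]{JM}.
\begin{enumerate}
\item[(V1)] $A_W$ is lower semicontinuous for pointwise convergence. For an effective divisor $\partial$ and a constant $C$, the set $\{\nu(\partial)=1,\ A_W(\nu)\le C\}$ is compact. (Izumi's inequality bounds each $\nu(g)$ on this set.)
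\item[(V2)] If $A_W(\nu)<\infty$, then $\nu\le\mu$ on $W$ for a divisorial $\mu$ with the same centre. There is a net of divisorial valuations $\nu_j\le\nu$ converging to $\nu$, such that on every higher model $A(\nu_j)\to A(\nu)$ and $\nu_j\|L\|\to\nu\|L\|$ for all big $L$. (Retract $\nu$ to log smooth models and decrease the weights slightly to rational numbers.)
\end{enumerate}

\subsection{Orders of tensors}
At the generic point of a prime divisor $E$, the module $\Omega^1(\log E)$ is spanned by the forms $\dd g/g$ with $g$ rational. We define $\ord_E$ of a rational tensor using this \emph{logarithmic} lattice, and extend to divisorial valuations by homogeneity. Thus $\ord_E(s)=A_s(E)$ for a volume form $s$, and
\[
\ord_E(\sigma)=\min_{g,h}\ \ord_E\frac{\{g,h\}}{gh}.
\]
This number is an integer (or $\infty$), and $E$ is conilpotent exactly when it is nonnegative. Restricting a valuation along a dominant Poisson map can only increase the order of $\sigma$. The same definitions apply to divisors over complete local rings, using continuous differentials.

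\subsection{Conilpotent valuations}
The Rees divisors of an ideal are the components of the exceptional divisor of its normalized blowup.

\begin{lemma}\label{lem:rees}
Let $R\to R'$ be a finite map of affine, or of complete local, $\CC$-algebras, with $R'$ a domain. Let $\fa\subset R$ be an ideal and $E$ a Rees divisor of $\fa R'$. Then the logarithmic lattice at $E$ is spanned by the forms $\dd h$ with $h\in R$, together with the forms $\dd g/g$, where $g$ runs over those members of a generating set of $\fa$ with $\ord_E(g)=\ord_E(\fa)$. If $E$ is centred at a closed point, the forms $\dd h$ can be omitted.

In particular, if $R\to R'$ is Poisson and $\fa$ satisfies \eqref{eq:conilp}, then $E$ is conilpotent.
\end{lemma}

\begin{proof}
The function field of $E$ is finite over the field generated by the residues of the functions $h$ and $g/g'$. Their differentials therefore span $\Omega^1_E$, and $\dd g/g$ has nonzero residue along $E$. For the last claim, \eqref{eq:conilp} shows that $\{h,h'\}$, $\{g,h\}/g$ and $\{g,g'\}/gg'$ have nonnegative order.
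\end{proof}

\begin{lemma}\label{lem:algebraic}
Let $\hS$ be the spectrum of a completed local ring of a normal variety $S$, and let $E$ be a divisor over $\hS$. Then the restriction $\nu$ of $\ord_E$ to $\CC(S)$ is divisorial or trivial.
\end{lemma}

\begin{proof}
Suppose $\nu$ is nontrivial. Starting from a resolution $S_0\to S$, let $S_{i+1}\to S_i$ be the blowup of the closure of the centre of $\nu$. Since $\hS\to S$ is a regular morphism, $S_i\times_S\hS$ is regular at the centre of $E$. The log discrepancy of $E$ over this scheme is a positive integer, and it drops whenever the centre of $\nu$ on $S_i$ has codimension at least two. So that centre is eventually a divisor.
\end{proof}

We will meet conilpotent valuations that are not divisorial, but they will be of the following kind.

\begin{definition}
A nontrivial valuation $\nu$ centred on a Poisson variety $X$ is \defn{approximable} if there are a divisorial valuation $\mu$ and a net of divisorial valuations $\nu_j\to\nu$ such that $\nu_j\le\nu\le\mu$ on $X$ and $\liminf\ord_{\nu_j}(\sigma)\ge0$.
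\end{definition}

Approximable valuations are conilpotent, and conilpotent divisorial valuations are approximable.

\section{Poles of polyvector fields}

\subsection{Twisted forms and base loci}
The following inequality underlies everything else in the paper. It does not involve a Poisson structure.

\begin{theorem}\label{thm:key}
Let $W$ be a smooth projective variety of dimension $n$, and let $s$ be a rational pluricanonical form with $A_s(E)>0$ for all divisors $E$ over $W$. Let $G\ge K_s$ be an effective $\QQ$-divisor, and let $N$ be a divisor such that $L=N+G$ is big. Then for every nonzero $\eta\in H^0(W,\Omega^j_W(N))$ and every divisor $E$ over $W$,
\[
\ord_E\|L\|\le\ord_E(\eta)+\ord_E(G).
\]
\end{theorem}

We first need the special Fujita approximations conjectured by C.~Li and constructed by Trusiani \cite[Theorem B]{Tru}. We include a short proof of the version that we use.

\begin{lemma}\label{lem:fujita}
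Let $L$ be big and let $\epsilon>0$. There are a smooth projective model $\pi\colon Y\to W$ and a decomposition $\pi^*L\sim_\QQ\alpha+F$, with $\alpha$ ample and $F$ effective, such that
\[
\alpha^n>\vol(L)-\epsilon\qquad\text{and}\qquad (F+K_{Y/W})\cdot\alpha^{n-1}<\epsilon .
\]
We may also require that $\pi$ be a log resolution of any given divisor, with exceptional locus included in the normal crossings condition.
\end{lemma}

\begin{proof}
Fix an ample divisor $H$ with $H-K_W$ ample. By \cite{BFJ}, the volume is $C^1$ on the big cone, with derivative $n\langle M^{n-1}\rangle$ at $M$. Put $h=\langle L^{n-1}\rangle\cdot H$. Choose a small rational $T>0$ with $\vol(L+TH)<\vol(L)+nT(h+\epsilon)$. Then choose an ordinary Fujita approximation $\alpha_0$ of $L$, on a model $Y_0$, with $\alpha_0^n>\vol(L)-nT\epsilon$ and $\alpha_0^{n-1}\cdot H>h-\epsilon$.

Put $M_t=\alpha_0+t(K_{Y_0/W}+H)$. Since $K_{Y_0/W}$ is exceptional, $\vol(M_T)\le\vol(L+TH)$. By the mean value theorem there is a rational $t\in(0,T)$ at which the derivative of $\vol(M_t)$ is less than $n(h+2\epsilon)$. Now $M_t/t$ is the sum of $K_{Y_0}$ and an ample divisor, so its section ring is finitely generated \cite{BCHM}. Hence on every sufficiently high smooth model $Y$ it has a Zariski decomposition. Let $P$ be the semiample positive part of $M_t$. Replacing $K_{Y_0/W}$ by $K_{Y/W}$ in the definition of $M_t$ changes neither the volumes nor $P$. Therefore
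\[
P^{n-1}\cdot(K_{Y/W}+H)<h+2\epsilon .
\]
Also $P^{n-1}\cdot H\ge\alpha_0^{n-1}\cdot H$, so $P^{n-1}\cdot K_{Y/W}<3\epsilon$.

We have $P^n\ge\alpha_0^n$, and $\pi^*(L+tH)-P$ is $\QQ$-effective. Since $L$ is big, $CL-H$ is $\QQ$-effective for some $C$. So a small perturbation $\alpha$ of $P/(1+Ct)$ is a Fujita approximation of $L$ for which $\vol(L)-\alpha^n$ and $K_{Y/W}\cdot\alpha^{n-1}$ are as small as we wish. Finally, $(F\cdot\alpha^{n-1})^2\le C'(\vol(L)-\alpha^n)$ by the orthogonality estimate \cite[Theorem 4.1]{BDPP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Put $B=G-K_s\ge0$. If $s$ is $m$-canonical, the measure $\mu=|s|^{2/m}$ has $L^p$ density for some $p>1$. Fix a K\"ahler form $\omega_W$ and smooth metrics $h_N,h_G$ on $N,G$. Let $\theta$ be the curvature of $h_L=h_Nh_G$, and let $g$ be the norm of the canonical section of $G$. The basic facts of pluripotential theory used below can be found in \cite{GZ}.

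We will fix $\epsilon,\tau\in(0,1)$, then take $(Y,\alpha,F)$ from Lemma \ref{lem:fujita} with very small error, and then take $\delta>0$ very small. Constants $C$ and $c$ are independent of all these choices.

\smallskip
\textbf{Step one: the metrics.}
Write $K=K_{Y/W}$, and assume that $\pi^*G+\pi^*B+K$ has normal crossings support. Fix a K\"ahler form $\omega_Y$. Let $D_i$ be the components of $\pi^*G$, $\pi^*B$, $K$ and $F$, and let $|x_i|\le1$ be smooth norms of their canonical sections. Give $D=\sum d_iD_i$ the smooth metric for which its canonical section has squared norm
\[
\kappa_D=\prod_i\left(\frac{|x_i|^2}{|x_i|^2+\delta^2}\right)^{d_i},
\]
and let $\Theta_D$ be its curvature. For $D=G,B,K,F$ we have $\beta_D:=\Theta_D+\chi\omega_Y\ge0$, where $\chi=C_Y\sum_i\delta^2/(|x_i|^2+\delta^2)$ and $C_Y$ is independent of $\delta$.

The coefficients of $G-B+K$ on $Y$ exceed $-1$. So the smooth volume forms $\mu_\delta=\mu/\kappa_{G-B+K}$ converge to $\mu$ in $L^p(Y)$ for some $p>1$. By Yau's theorem \cite{Yau}, there is a K\"ahler form $\omega\in c_1(\alpha)$ with $\omega^n$ a constant multiple of $\mu_\delta$. The constant lies between $c$ and $C$, and
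\[
\Ric(\omega)=\Theta_B-\Theta_G-\Theta_K\ge-\beta_G-\beta_K .
\]
Write $\omega+[F]=\pi^*\theta+dd^c\Phi$ with $\sup\Phi=0$. Then $\Phi$ descends to a $\theta$-psh function on $W$. Equip $\pi^*N=\pi^*L-\pi^*G$ with the smooth metric $h_N\,(g^2/\kappa_G)\,\kappa_F\,e^{-\Phi}$, whose curvature is $\omega+\Theta_F-\Theta_G$. Using this metric and $\omega$,
\begin{equation}\label{eq:norm}
|\eta|^2=|\eta|^2_{\omega,h_N}\cdot\frac{g^2}{\kappa_G}\cdot\kappa_F\cdot e^{-\Phi}.
\end{equation}
Here $g^2\le g^2/\kappa_G\le C$ for small $\delta$, and $\kappa_F\le1$ tends to $1$ almost everywhere.

\smallskip
\textbf{Step two: the Bochner formula.}
Let $\Delta=\tr_\omega dd^c$. The Ricci form acts on $j$-forms with eigenvalues at least $-\tr_\omega(\beta_G+\beta_K)$. Hence
\[
\Delta\log|\eta|^2\ge-\tr_\omega(\beta_G+\beta_K)-\tr_\omega(\omega+\beta_F-\beta_G).
\]
It follows that the smooth function $u=\log(1+|\eta|^2)$ satisfies
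\begin{equation}\label{eq:bochner}
\Delta u\ge-n-\rho,\qquad\text{where}\quad\rho=\tr_\omega(\beta_K+\beta_F)\ge0 .
\end{equation}
We claim that $\int\rho\,\omega^n$ can be made arbitrarily small. Indeed,
\[
\int\rho\,\omega^n=n(K+F)\cdot\alpha^{n-1}+2n\int\chi\,\omega_Y\wedge\omega^{n-1},
\]
and the first term is small by the choice of $Y$. For fixed $Y$, the potentials of $\omega$ are bounded uniformly in $\delta$ \cite{Kol}. So $\int-\log|x_i|^2\,\omega_Y\wedge\omega^{n-1}$ is bounded by the Chern--Levine--Nirenberg inequality. Since
\[
\frac{\delta^2}{|x_i|^2+\delta^2}\le\delta+\frac{\log|x_i|^2}{\log\delta},
\]
the second term tends to zero with $\delta$.

Next, \eqref{eq:norm} gives $0\le u-\Phi\le C+j\log(1+\tr_\omega\omega_W)-2\Phi$. The integral $\int\omega_W\wedge\omega^{n-1}$ is at most $C$. Normalized $\theta$-psh functions are bounded in every $L^{p'}$ with $p'<\infty$, both on $W$ and on $Y$. So $\int|\Phi|\,\mu\le C$, and the same holds for $\mu_\delta$ when $\delta$ is small. Thus
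\begin{equation}\label{eq:L1}
\int(u-\Phi)\,\omega^n\le C .
\end{equation}

\smallskip
\textbf{Step three: an upper bound for $u$.}
By \eqref{eq:L1}, there is a constant $C_\epsilon$, depending only on $\epsilon$, such that the closed set $Z=\{u-\Phi\ge C_\epsilon\}$ has volume less than $\frac12(\epsilon/3)^n\alpha^n$. Choose a smooth function $f>0$ with $f\ge(3/\epsilon)^n$ on $Z$ and $\int f\omega^n=\alpha^n$. Solve $(\omega+dd^c\psi)^n=f\omega^n$, normalized so that the $\theta$-psh function $\Psi=\Phi+\psi$ has supremum zero.

Put $w=u+\epsilon\psi-C_\epsilon$. On $\{w>0\}$ we have $u-\Phi\ge u-\epsilon\Phi\ge C_\epsilon$, so this set lies in $Z$. There, \eqref{eq:bochner} and the inequality $\Delta\psi\ge nf^{1/n}-n$ give $\Delta w\ge n-\rho$. Since $\int_{\{w>0\}}\Delta w\,\omega^n\le0$, the set $\{w>0\}$ has volume at most $\frac1n\int\rho\,\omega^n$. We conclude that
\begin{equation}\label{eq:upper}
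u\le C_\epsilon+\epsilon|\Psi|
\end{equation}
outside a set of arbitrarily small $\mu$-measure.

\smallskip
\textbf{Step four: a lower bound for $u$.}
Fix a smooth model containing $E$, and a chart $(z_1,\dots,z_n)$ at a general point of $E=\{z_1=0\}$. For small $\tau$, the region
\[
Q_\tau=\{\tau<|z_1|<2\tau,\ |z_2|,\dots,|z_n|<1\}
\]
embeds in $W$. Let $\omega_\tau$ be the Euclidean form in the coordinates $(z_1/\tau,z_2,\dots,z_n)$. On a slightly larger region we have $\omega_W^n\ge c\,\tau^{2A_W(E)}\omega_\tau^n$. The uniform Skoda estimate on $W$ and Jensen's inequality show that the integrals of $|\Phi|$ and $|\Psi|$ against $\omega_\tau^n$ over this region are at most $C|\log\tau|$. Testing $\omega\le\theta+dd^c\Phi$ against a cutoff function gives the same bound for the integral of $\tr_{\omega_\tau}\omega$ over $Q_\tau$. So on at least half of $Q_\tau$,
\begin{equation}\label{eq:half}
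|\Psi|+\tr_{\omega_\tau}\omega\le C|\log\tau| .
\end{equation}
For fixed $\tau$, half of $Q_\tau$ has $\mu$-measure bounded away from zero. Hence for suitable $Y$ and $\delta$ there is a point of $Q_\tau$ at which \eqref{eq:upper} and \eqref{eq:half} hold and $\kappa_F\ge\frac12$.

The generic Lelong number of $\Phi$ along $E$ is $\ord_E(F)\ge\ord_E\|L\|$. The maximum principle in $z_1$ then gives $\Phi\le\ord_E\|L\|\log|z_1|^2+C$. On $Q_\tau$ we also have
\[
g^2\ge c\,\tau^{2\ord_E(G)},\qquad |\eta|^2_{\omega,h_N}\ge c\,\tau^{2\ord_E(\eta)}(\tr_{\omega_\tau}\omega)^{-j}.
\]
Substituting in \eqref{eq:norm} at the chosen point, we find
\[
2\bigl(\ord_E\|L\|-\ord_E(\eta)-\ord_E(G)\bigr)|\log\tau|\le C_\epsilon+C\epsilon|\log\tau|+j\log|\log\tau|+C .
\]
Divide by $|\log\tau|$, let $\tau\to0$, and then let $\epsilon\to0$.
\end{proof}

\subsection{Quasi-affine varieties}
Let $U$ be a smooth quasi-affine variety. A valuation is \defn{bounded} if it is nonnegative on $\cO(U)$. We use smooth projective compactifications $W$ of $U$ for which $\partial=W\setminus U$ is a divisor.

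\begin{proposition}\label{prop:poles}
Let $s$ be a nonzero regular pluricanonical form on $U$. Suppose there is a finitely generated subalgebra $R_1\subset\cO(U)$ such that $A_s(E)>0$ for every divisor $E$ with $\ord_E\ge0$ on $R_1$. Let $\xi$ be a regular polyvector field on $U$. Then there is a big effective $\QQ$-divisor $L$, supported on the boundary of some compactification, such that
\[
\ord_\nu(\xi)\ge-A_s(\nu)-\bigl(\nu(L)-\nu\|L\|\bigr)
\]
for all divisorial $\nu$. The term $\nu(L)-\nu\|L\|$ vanishes for every bounded valuation.
\end{proposition}

\begin{proof}
Choose $W$ so that generators $b_1,\dots,b_l$ of $R_1$ define a morphism $(1:b_1:\dots:b_l)$ to projective space. Let $H$ be the pullback of the hyperplane at infinity. A divisor $E$ is nonnegative on $R_1$ exactly when $\ord_E(H)=0$. Checking on a log resolution, we see that $A_s(E)+M\ord_E(H)>0$ for all $E$ when $M$ is large. Let $H'\sim_\QQ MH$ be a general effective divisor with small coefficients, and let $s'$ be a rational pluricanonical form with $K_{s'}=K_s+MH-H'$. Then $A_{s'}(E)>0$ for all $E$.

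Write $K_s=K_s^+-K_s^-$ with $K_s^-$ supported on $\partial$, and put $G=K_s^++MH\ge K_{s'}$. Let $D\ge\partial$ be a divisor supported on $\partial$ that bounds the poles of $\xi$. For a rational volume form $s_0$, the contraction $\eta=\iota_\xi s_0$ is a regular form with values in $N=D-\Div(s_0)$. As such, its order is $\ord_E(\xi)+A_W(E)+\ord_E(D)$. We have
\[
N+G\sim_\QQ L:=D+K_s^-+MH,
\]
and $L$ is big because $U$ is quasi-affine. Theorem \ref{thm:key} gives
\[
\ord_E\|L\|\le\ord_E(\xi)+A_s(E)+\ord_E(L),
\]
as required. Finally, each member of $|kL|$ has the form $kL+\Div(b)$ with $b\in\cO(U)$. So $\nu\|L\|=\nu(L)$ when $\nu$ is bounded.
\end{proof}

\section{Construction of conilpotent centres}

\subsection{Log canonical thresholds}
For a graded sequence of ideals $\fa_\bullet$, put $\mu(\fa_\bullet)=\inf_k\mu(\fa_k)/k$ and $\lct(\fa_\bullet)=\sup_kk\lct(\fa_k)=\inf_\mu A_X(\mu)/\mu(\fa_\bullet)$. We first show that a bound on the order of $\sigma$ along some valuations propagates to those that nearly compute the threshold of their valuation ideals.

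\begin{proposition}\label{prop:lc}
Let $X$ be a klt Poisson variety, let $e\ge0$, and let $\nu_1,\dots,\nu_l$ be divisorial valuations centred on $X$ with $\ord_{\nu_i}(\sigma)\ge-e$. Put $\fa_k=\{g:\nu_i(g)\ge k\text{ for all }i\}$ and $c=\lct(\fa_\bullet)$. Then every divisorial valuation $\mu$ centred on $X$ with $\mu(\fa_\bullet)>0$ satisfies
\[
\ord_\mu(\sigma)\ge-A_X(\mu)+(c-e)\,\mu(\fa_\bullet).
\]
\end{proposition}

\begin{proof}
Shrink $X$ around the centre of $\mu$, discarding any $\nu_i$ that no longer has a centre; this can only increase $c$. We may thus assume that $X$ is affine and that $mK_X$ has a generator $s_X$. Fix rational numbers $0<c'<c$ and $e'\ge e$. The statement is invariant under rescaling all the $\nu_i$. So we may assume that they are integer-valued, that $c'$ and $e'$ are integers, and that $c-c'\ge1$.

Let $\tilde\nu_i$ be the Gauss extension of $\nu_i$ to $\CC(X)(t)$ with $\tilde\nu_i(t)=1$. The extended Rees algebra $R=\bigoplus_{k\in\mathbb Z}\fa_kt^{-k}$ is the intersection of $\cO(X)[t^{\pm1}]$ with the valuation rings of the $\tilde\nu_i$. It is a Krull domain, so after discarding redundant valuations, each of these rings is a localization of $R$. Choose $k$ with $k\lct(\fa_k)>c'$. Choose a normal finitely generated subalgebra $R_1\subset R$ that contains $\cO(X)[t]$ and $\fa_kt^{-k}$, and on which each $\tilde\nu_i$ is the order along a prime divisor. Let $U$ be the smooth locus of $\Spec R_1$ minus the other components of $\{t=0\}$. Then $\cO(U)=R$.

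Extend $\sigma$ so that $t$ is a Casimir, and put
\[
\xi=t^{e'}\sigma,\qquad s=s_X\wedge\bigl(t^{-c'}\,\dd t/t\bigr)^{\otimes m}.
\]
Both are regular on $U$, since $\ord_{\tilde\nu_i}(\xi)\ge0$ and $A_s(\tilde\nu_i)=A_X(\nu_i)-c'\ge c-c'\ge1$.

Let $E$ be a divisor centred on $\Spec R_1$. If $\ord_E(t)=0$, then $A_s(E)>0$ because $X$ is klt. Otherwise we use that $X\times\mathbb A^1$ is log canonical with boundary $\{t=0\}$ and the ideal $\fa_k^{\lct(\fa_k)}$. This gives
\[
A_s(E)+c'\ord_E(t)\ge\lct(\fa_k)\ord_E(\fa_k)\ge k\lct(\fa_k)\ord_E(t),
\]
and again $A_s(E)>0$. So Proposition \ref{prop:poles} applies.

For rational $0\le w\le\mu(\fa_\bullet)$, the Gauss extension of $\mu$ that gives $t$ the value $w$ is bounded and divisorial. Therefore $e'w+\ord_\mu(\sigma)\ge-A_X(\mu)+c'w$. Now let $(c',e',w)$ tend to $(c,e,\mu(\fa_\bullet))$.
\end{proof}

\subsection{From valuations to centres}
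We use Xu's theorem \cite[Theorem 1.1]{Xu}: on a klt variety, a finite log canonical threshold of a graded sequence of ideals is computed by a quasi-monomial valuation.

\begin{theorem}\label{thm:centre}
Let $\nu$ be an approximable valuation on a quasi-projective klt Poisson variety $X$, with valuation ideals $\fa_\bullet$. Then $c=\lct(\fa_\bullet)$ is finite, and the following hold.
\begin{enumerate}
\item Let $E$ be a divisor over $X$ with $\ord_E(\fa_\bullet)>0$ and $A_X(E)-c\ord_E(\fa_\bullet)<1$. Then $E$ is conilpotent, and the Rees algebra of its valuation ideals is finitely generated.
\item The closure of the centre of any quasi-monomial valuation computing $c$ is the support of a conilpotent centre.
\end{enumerate}
In particular, the closure of the centre of $\nu$ contains the support of a conilpotent centre.
\end{theorem}

\begin{proof}
A divisorial valuation $\mu\ge\nu$ has $\mu(\fa_\bullet)\ge1$, so $c<\infty$. Let $\nu_j$ be the approximating net, with valuation ideals $\fa^j_\bullet$. Since $\nu_j\le\nu$, we have $\fa^j_k\subset\fa_k$. Since $\nu_j(\fa_k)\to\nu(\fa_k)\ge k$ for each $k$, we have $\liminf\lct(\fa^j_\bullet)\ge c$. Applying Proposition \ref{prop:lc} to $\nu_j$ and passing to the limit gives
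\[
\ord_E(\sigma)\ge-\bigl(A_X(E)-c\ord_E(\fa_\bullet)\bigr)>-1
\]
for $E$ as in (1). The left-hand side is an integer, so $E$ is conilpotent.

For suitable $k$ and rational $c'<\lct(\fa_k)$, the pair $(X,\fa_k^{c'})$ is klt and $E$ has log discrepancy less than one. Such a divisor can be extracted, and the Rees algebra of its valuation ideals $\mathfrak b_\bullet$ is finitely generated \cite[Corollaries 1.3.2 and 1.4.3]{BCHM}. This proves (1). Note also that $\mathfrak b_{2k}=\mathfrak b_k^2$ for sufficiently divisible $k$, and then $\mathfrak b_k$ satisfies \eqref{eq:conilp}.

For (2), let the valuation be monomial with weights $a\in\mathbb R_{>0}^d$ on some log smooth model. The function $A_X(\mu)-c\mu(\fa_\bullet)$ of the weights is homogeneous and convex, hence Lipschitz near $a$, and it vanishes at $a$. By Dirichlet's theorem, there are integer vectors arbitrarily close to positive integer multiples of $a$. Such a vector defines a divisor $E$ with the same centre that satisfies the hypotheses of (1). The last claim now follows from Xu's theorem.
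\end{proof}

\subsection{Subvarieties}
\begin{proof}[Proof of Theorem \ref{thm:sub}]
Let $d$ be the codimension of $Y$. By Lemma \ref{lem:rees}, the valuation $\nu=\ord_Y$ is conilpotent. By Theorem \ref{thm:centre}, no quasi-monomial valuation computing $\lct(\fa_\bullet)$ is centred in $Y_{\mathrm{sing}}$. Away from $Y_{\mathrm{sing}}$ the threshold is $d$, and the only log canonical centre is $Y$. So $\lct(\fa_\bullet)=d$, and it is computed by $\nu$. Part (1) of Theorem \ref{thm:centre} then shows that $\fa_\bullet$ is finitely generated.

Hence for divisible $k$ the pair $(X,\fa_k^{d/k})$ is log canonical, with $Y$ as its only log canonical centre. A minimal log canonical centre of a pair on a smooth variety is normal with rational singularities \cite{Kaw}, \cite[Theorem 7.2]{FG}.
\end{proof}

\section{Finite generation}

\begin{theorem}\label{thm:fg}
Let $U$ be a smooth quasi-affine Poisson variety with a nowhere vanishing volume form $s$. Then at least one of the following holds.
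\begin{enumerate}
\item $\cO(U)$ is finitely generated, and $V=\Spec\cO(U)$ is Gorenstein with canonical singularities.
\item There is a bounded valuation with no centre on $U$ that is approximable on every smooth projective model of $U$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a compactification $W$ with boundary $\partial$. Fix a finitely generated $R_0\subset\cO(U)$ for which $U\to\Spec R_0$ is an open immersion, and a nonzero $g\in R_0$ vanishing on the complement of $U$. For $c\ge0$ put
\[
\cV_c=\{\nu:\nu(\partial)=1,\ A_s(\nu)+c\,\nu(g)\le0\}.
\]
The poles of $s$ and $g$ lie on $\partial$, so $A_W$ is bounded on $\cV_c$. By (V1), $\cV_c$ is compact. Consequently, if it has no bounded element, then there is a finitely generated algebra $R_0\subset R_1\subset\cO(U)$ on which no element of $\cV_c$ is nonnegative. In that case
\begin{equation}\label{eq:klt}
A_s(E)+c\ord_E(g)>0\quad\text{for all divisors $E$ centred on }\Spec R_1,
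\end{equation}
the inequality being obvious for divisors centred on $U$.

\smallskip
\textbf{Case one: $\cV_0$ has no bounded element.}
Take $c=0$ in \eqref{eq:klt}. Choose a projective resolution $W'\to\Spec R_1$, isomorphic over $U$, such that $D=W'\setminus U$ is a normal crossings divisor. Then $K_{W'}=\Div(s)$ is effective and supported on $D$. The relative section ring of $K_{W'}+\frac12D$ is finitely generated \cite{BCHM}. This divisor is effective with support exactly $D$, so $\cO(U)$ is a quotient of that ring. Thus $V$ is a normal affine variety in which $U$ has complement of codimension at least two. The form $s$ generates $\omega_V$, and \eqref{eq:klt} says that $V$ is canonical. In particular $V$ is Cohen--Macaulay, and (1) holds.

\smallskip
\textbf{Case two: $\cV_0$ has bounded elements.}
These form a compact set. Each is centred in $\Spec R_0\setminus U$, so is positive on $g$. Hence the upper semicontinuous function $-A_s(\nu)/\nu(g)$ attains its maximum $c_0\ge0$ on this set, say at $\nu$.

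For rational $c>c_0$, the set $\cV_c$ has no bounded element. By \eqref{eq:klt}, Proposition \ref{prop:poles} applies to $\sigma$ and the pluricanonical form $(g^cs)^{\otimes m}$, for divisible $m$. Let $\nu_j\to\nu$ be the net from (V2). Since $\nu$ is bounded, $\nu_j(L)-\nu_j\|L\|\to0$, and therefore
\[
\liminf\ord_{\nu_j}(\sigma)\ge-A_s(\nu)-c\,\nu(g)=-(c-c_0)\,\nu(g).
\]
Letting $c\to c_0$ proves (2).
\end{proof}

\section{Du Val points}

\subsection{Strategy}
Most of this section is devoted to the following statement, which does not require $X$ to be klt.

\begin{proposition}\label{prop:DV}
Let $X$ be a normal affine Poisson variety such that no approximable valuation is centred in $\Sigma$. Then every point of $X$ is a Du Val point.
\end{proposition}

We keep these hypotheses until Section \ref{sec:end}. Let $2r$ be the generic rank of $\sigma$, put $q=\dim X-2r$ and $U=X\setminus\Sigma$, and fix a closed point $p\in\Sigma$. Hamiltonian flows preserve $\Sigma$, so a divisorial component of $\Sigma$ would be conilpotent. Hence $\Sigma$ has codimension at least two, and $\cO(U)=\cO(X)$.

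\subsection{Transverse frames}
Let $P\to U$ be the $\GL_q$-bundle of frames of the conormal bundle of the symplectic foliation. It is quasi-affine, and it carries a tautological $\CC^q$-valued one-form $\theta=(\theta_1,\dots,\theta_q)$. The Bott connection lifts $\sigma$ to $P$. Explicitly, take Darboux coordinates $(x,y,z)$ on $U$, with $z_1,\dots,z_q$ Casimirs. Then $\theta=g\,\dd z$ for a fibre coordinate $g\in\GL_q$, and the lift is $\sum\partial_{x_i}\wedge\partial_{y_i}$ in the coordinates $(x,y,z,g)$. The product
\[
s=\bigwedge_i(\dd x_i\wedge\dd y_i)\wedge\theta_1\wedge\dots\wedge\theta_q\wedge\frac{\dd g}{(\det g)^q}
\]
is a globally defined algebraic volume form. Hamiltonian flows preserve both $s$ and $\theta$.

\begin{lemma}\label{lem:V}
The scheme $V=\Spec\cO(P)$ is a Gorenstein variety with canonical singularities. We have $V/\!\!/\GL_q=X$, and the preimage of $U$ in $V$ is $P$.
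\end{lemma}

\begin{proof}
If $X_h\subset U$ is a principal open subset, then $P|_{X_h}$ is affine with coordinate ring $\cO(P)[1/h]$. This proves the statement about the preimage. It also shows that a bounded valuation with no centre on $P$ restricts to a valuation centred in $\Sigma$. A valuation as in part (2) of Theorem \ref{thm:fg} would therefore restrict to an approximable valuation centred in $\Sigma$, as one sees on a model of $P$ that maps to a compactification of $X$. So part (1) holds. Finally, $\cO(P)^{\GL_q}=\cO(U)=\cO(X)$.
\end{proof}

If $q=0$, then $V=X$ has symplectic singularities and we are done. Assume from now on that $q\ge1$.

\subsection{Codimension two}
Outside a subset of codimension three, $V$ has quotient singularities \cite[Proposition 9.3]{GKKP}. There it is the coarse space of an orbifold whose charts are \'etale over $V$ in codimension one. The tensors $\sigma$, $s$ and $\theta$ extend to these charts, and $s$ remains nowhere zero.

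\begin{lemma}\label{lem:codim2}
On each chart, the zero locus of $\theta_1\wedge\dots\wedge\theta_q$ has codimension at least three.
\end{lemma}

\begin{proof}
The zero locus lies over $V\setminus P$, which has codimension at least two. Suppose it has a component $Z$ of codimension two. Hamiltonian flows preserve $Z$, so its ideal $I$ is Poisson. At a general point of $Z$, write $I=(x,y)$ and $\{x,y\}\equiv ax+by \bmod I^2$. The Hamiltonian vector fields of $x$ and $y$ vanish on $Z$, and their divergences along $Z$ are $b$ and $-a$. They preserve $s$, so $a$ and $b$ vanish on $Z$. Hence $I$ satisfies \eqref{eq:conilp} generically, and $\ord_Z$ is conilpotent by Lemma \ref{lem:rees}. Its restriction to $\CC(X)$ is a conilpotent divisorial valuation centred in $\Sigma$, a contradiction.
\end{proof}

We obtain an open set $V^\circ\subset V$, with complement of codimension at least three, underlying an orbifold on which the $\theta_i$ are everywhere independent. Since $V$ is affine and Cohen--Macaulay,
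\begin{equation}\label{eq:H1}
H^1(V^\circ,\cO)=0 .
\end{equation}

\subsection{Casimirs}\label{sec:casimirs}
Let $v$ be a point of the closed orbit in $V$ over $p$.

\begin{lemma}\label{lem:integrals}
There are $f=(f_1,\dots,f_q)$ in the maximal ideal of $\widehat\cO_{V,v}$ and $M\in\GL_q(\widehat\cO_{V,v})$ such that $\dd f=M\theta$.
\end{lemma}

\begin{proof}
Let $\fw=\prod_{k\ge0}\fw_k$ be the Lie algebra of formal vector fields in variables $u_1,\dots,u_q$, where $\fw_k$ consists of those with coefficients homogeneous of degree $k$. View $\theta=\sum\theta_i\partial_{u_i}$ as a form with values in $\fw_0$. We first construct a Godbillon--Vey sequence: a reflexive $\fw$-valued one-form $\vartheta=\theta+\theta^{(1)}+\theta^{(2)}+\cdots$ on $V$ with
\[
\dd\vartheta+\tfrac12[\vartheta,\vartheta]=0 .
\]
On the orbifold $V^\circ$, the $\theta_i$ are locally part of a coframe. The operator $[\theta,-]=\sum\theta_i\wedge\partial_{u_i}$ is then a polynomial de Rham differential in the variables $u$. So the sequence
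\[
0\to\cO\otimes\fw_{k+2}\to\Omega^1\otimes\fw_{k+1}\to\Omega^2\otimes\fw_k\to\Omega^3\otimes\fw_{k-1}
\]
is exact, except at $\Omega^2\otimes\fw_0$, where the image consists of the forms in the ideal generated by the $\theta_i$. Suppose that $\theta,\dots,\theta^{(k)}$ solve the equation in degrees less than $k$. The error in degree $k$ is locally in the image of $[\theta,-]$. For $k=0$ this is the integrability of $\theta$, and for $k>0$ it is the Bianchi identity. By \eqref{eq:H1}, the error is globally in the image, which gives $\theta^{(k+1)}$.

Thus $\nabla=\dd+\vartheta$ is a flat connection on $\cO[[u]]$. Let $V'\to V$ be a resolution on which the reduced fibre $D$ over $v$ is a normal crossings divisor, with ideal $I$. Reflexive forms on $V$ extend to $V'$ \cite[Theorem 1.4]{GKKP}. They restrict to zero on each component of $D$, by functoriality of their pullback \cite[Theorem 5.2]{Keb}. So the coefficients of $\vartheta$ are sections of $I\Omega^1(\log D)$.

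For $k\ge1$, the complex $I^k\Omega^\bullet(\log D)/I^{k+1}\Omega^\bullet(\log D)$ is acyclic, because its residues are positive. We use this to solve $\nabla\tilde f=0$ order by order, starting from $\tilde f=u$ modulo $I$. Suppose that locally $\nabla\tilde f\equiv0$ modulo $I^k$. Flatness gives $\dd(\nabla\tilde f)=-\vartheta\wedge\nabla\tilde f\equiv0$ modulo $I^{k+1}$. Hence there is a unique correction with coefficients in $I^k/I^{k+1}$ that makes $\nabla\tilde f\equiv0$ modulo $I^{k+1}$. By uniqueness the local solutions glue. By the theorem on formal functions, they give $\tilde f\in\widehat\cO_{V,v}[[u]]^q$ with $\nabla\tilde f=0$ and $\tilde f(v,u)=u$. Setting $u=0$ gives the claim, with $f=\tilde f|_{u=0}$ and $M=-\partial_u\tilde f|_{u=0}$.
\end{proof}

\begin{lemma}
The stabilizer $\Gamma\subset\GL_q$ of $v$ is finite.
\end{lemma}

\begin{proof}
Let $\zeta\in\mathfrak{gl}_q$ generate a vector field $\zeta_V$ that vanishes at $v$. Since $\theta(\zeta_V)=0$, we have $\zeta_V(f)=0$. Taking the Lie derivative of $\dd f=M\theta$ gives $\zeta_V(M)+M\zeta=0$. At $v$ the first term vanishes, so $\zeta=0$.
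\end{proof}

By Luna's slice theorem \cite{Luna}, there is an affine $\Gamma$-stable slice $S$ through $v$ such that $\GL_q\times_\Gamma S\to V$ and $S/\Gamma\to X$ are \'etale. Thus $S$ is Gorenstein and canonical. Since $\GL_q$ acts freely on $P$, the group $\Gamma$ acts freely over $U$, and $S\to X$ is \'etale there. By normality, the bracket lifts to $S$.

Put $\hR=\widehat\cO_{S,v}$, with maximal ideal $\fm$, and $\hS=\Spec\hR$. Then $\hR^\Gamma=\widehat\cO_{X,p}$. We write $\Sigma$ also for its preimage in $\hS$, and $f_i$ for their restrictions to $\hS$. Outside $\Sigma$, the forms $\dd f_i$ are a frame of the conormal bundle of the foliation. Therefore the $f_i$ are Casimirs, and $Y=\Spec\hR/(f)$ is regular and symplectic of codimension $q$ outside $\Sigma$.

\subsection{The central fibre}
By Lemma \ref{lem:algebraic} and our hypothesis,
\begin{equation}\label{eq:none}
\text{no conilpotent divisor over $\hS$ is centred in $\Sigma$.}
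\end{equation}
The ideal $(f)$ satisfies \eqref{eq:conilp}, and every component of $Y$ is the centre of one of its Rees divisors. So by Lemma \ref{lem:rees}, no component of $Y$ lies in $\Sigma$. Hence $f$ is a regular sequence, and $Y$ is Gorenstein and reduced.

\begin{lemma}\label{lem:disc}
Every divisor $E$ over $\hS$ centred in $\Sigma$ satisfies $A_{\hS}(E)-q\ord_E(f)\ge1$.
\end{lemma}

\begin{proof}
Let $c=\lct(f)$ be the threshold of the ideal $(f)$. We claim that
\begin{equation}\label{eq:casimir}
\ord_E(\sigma)\ge-\bigl(A_{\hS}(E)-c\ord_E(f)\bigr)
\end{equation}
for every divisor $E$ over $\hS$ centred in $Y$.

The ideal $\mathfrak b=(f)+\fm^N$ comes from $S$, and $\lct(\mathfrak b)\ge c$. It is generated by monomials of degree $N$ together with regular functions congruent to the $f_i$ modulo $\fm^{2N+1}$. The bracket of any two of these generators lies in $\fm^{2N-2}$. Normalize the Rees valuations $\nu_i$ of $\mathfrak b$ by $\nu_i(\mathfrak b)=1$. Then $\nu_i(\fm)\ge1/N$, so $\ord_{\nu_i}(\sigma)\ge-2/N$ by Lemma \ref{lem:rees}. The graded sequence defined by the $\nu_i$ consists of the integral closures of the powers of $\mathfrak b$. Applying Proposition \ref{prop:lc} and letting $N\to\infty$ proves \eqref{eq:casimir} for divisors centred at $v$.

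Any other divisor $E$ meets a divisor $E'$ over $v$ on a suitable log resolution. The monomial valuations with weights $(1,\epsilon)$ along $E$ and $E'$, for rational $\epsilon>0$, are divisorial and centred at $v$. Applying \eqref{eq:casimir} to them and letting $\epsilon\to0$ proves the claim.

Since $\ord_E(\sigma)$ is an integer, \eqref{eq:none} and \eqref{eq:casimir} give $A_{\hS}(E)-c\ord_E(f)\ge1$ for all $E$ centred in $\Sigma\cap Y$. For other $E$ centred in $\Sigma$, this holds because $\hS$ is canonical. So $c$ is computed outside $\Sigma$, where $\hS$ and $Y$ are regular, and $c=q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:DV}]
Replace the $f_i$ by general linear combinations, and put $D_i=\{f_i=0\}$. On a log resolution of $(f)$, $\Sigma$ and $v$, the pullback of $D_i$ is the fixed divisor of $(f)$ plus a general member of a free linear system. By Bertini's theorem and Lemma \ref{lem:disc}, every divisor centred in $\Sigma$ has log discrepancy at least one for the pair $(\hS,\sum D_i)$. Outside $\Sigma$, this pair has normal crossings.

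Take a log resolution of the pair that is an isomorphism outside $\Sigma$. The strict transforms of the $D_i$ intersect in a resolution $\pi\colon\tilde Y\to Y$. Let $s_S$ generate $\omega_{\hS}$. The pullback of $s_S/f_1\cdots f_q$ has poles only along these strict transforms, so its residue is regular on $\tilde Y$. This residue generates $\omega_Y$, and hence $\pi_*\omega_{\tilde Y}=\omega_Y$. Since $Y$ is Gorenstein, it follows that $Y$ is normal and canonical.

Up to a unit, $s_S$ is the product of $\theta_1\wedge\dots\wedge\theta_q$ and the leafwise Liouville form. Because $\dd f=M\theta$, the residue pairs with $\sigma^r|_Y$ to give a unit. So the bracket is nondegenerate on the regular locus of $Y$, and $Y$ is a symplectic singularity.

Finally, for $\gamma\in\Gamma$, the function $\gamma^*f_i$ is a Casimir in $\fm$, so it vanishes on $Y$. Thus $\Gamma$ preserves $Y$. It acts faithfully on $Y$, since it acts freely outside $\Sigma$.
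\end{proof}

\subsection{Conclusion}\label{sec:end}
It remains to check that Du Val points cannot be blown up.

\begin{lemma}\label{lem:converse}
Let $p$ be a Du Val point, with $Y$ as in Definition \ref{def:DV}. Then $Y$ does not map into $\Sigma$, and every proper ideal $\fa\subset\widehat\cO_{X,p}$ satisfying \eqref{eq:conilp} vanishes on $Y$.
\end{lemma}

\begin{proof}
At the generic point of $Y$, the ring $\hR$ is regular, the $\dd f_i$ are independent, and $\Gamma$ has trivial inertia. So $X$ is smooth at the image of this point. The rank of $\sigma$ there is $2r=\dim Y$, which is the largest possible in the presence of the Casimirs $f_i$. This proves the first claim.

If $\fa\cO_Y\ne0$, then by Lemma \ref{lem:rees} it has a conilpotent Rees divisor $E$. Thus $\ord_E(\sigma^r|_Y)\ge0$. But $\sigma^r|_Y$ is dual to a generator of $\omega_Y$, so this says $A_Y(E)\le0$. This is impossible, since $Y$ is canonical.
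\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:rees} shows that (2) implies (1). If (1) holds, then by Theorem \ref{thm:centre} no approximable valuation is centred in $\Sigma$. This gives (2), and it gives (3) by Proposition \ref{prop:DV} applied to affine open subsets. Lemma \ref{lem:converse} shows that (3) implies (1).

If $X$ is smooth, then $S\to X$ is \'etale by purity of the branch locus, so $\Gamma$ is trivial. The holomorphic forms $\theta_i$ on the germ $(S,v)$ are independent outside codimension two, and they are formally generated by exact forms. By Malgrange's theorem \cite[Th\'eor\`eme 3.1]{Mal}, the equation $\dd f=M\theta$ then has a holomorphic solution with $M$ invertible. The arguments above apply to this solution as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symp}]
If $X$ has symplectic singularities, apply Lemma \ref{lem:converse} with $q=0$ and $\Gamma$ trivial. Conversely, suppose that there are no such ideals. By Theorem \ref{thm:main}, every point is Du Val. If $q>0$, then $\prod_{\gamma}\gamma^*f_1$ is a nonzero Casimir in the maximal ideal of $\widehat\cO_{X,p}$, and it generates an ideal satisfying \eqref{eq:conilp}. So $q=0$. Thus $\sigma$ is generically nondegenerate and $\Sigma$ has codimension at least two. The top power of $\sigma$ then trivializes $-K_X$. A klt variety with Cartier canonical divisor is Gorenstein and canonical, so $X$ has symplectic singularities.
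\end{proof}

\end{document}
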